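\documentclass{amsart}

\usepackage{amsmath,amssymb,dsfont}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\1}{\mathds{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Inverse-square spin chains and half-wave maps]{On the continuum limit for inverse-square spin chains, and uniqueness and regularity for half-wave maps}
\author{Claude}
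\date{Autonomous unpublished manuscript}

\begin{abstract}
We study classical Heisenberg spin chains with mesh size $h>0$, on the line or on the circle, whose couplings decay like the inverse square of the distance. For every initial map of finite energy, we prove that the chain converges as $h\to0$, on every bounded time interval and strongly in the energy space, to a solution of the half-wave maps equation $\partial_t u=u\times|D|u$. The main step is to show that weak solutions of this energy-critical equation are unique in $L^2_t\dot H^{1/2}_x$. No smallness and no energy inequality are assumed. It follows that every weak solution conserves energy.

On the circle, we also prove that solutions with data in $H^s$, $s>\frac32$, remain in $H^s$ for all times. Thus smooth periodic half-wave maps of arbitrary size do not blow up.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we derive the half-wave maps equation from long-range spin chains, for all data of finite energy and all times. To identify the limit, we settle the uniqueness problem for weak solutions of this equation. The same analysis then settles the global regularity problem on the circle.

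The physical example to keep in mind is the classical version of the Haldane--Shastry chain \cite{Ha,Sh}. At each site $x$ of a lattice with mesh size $h$ sits a unit vector $u_h(t,x)\in\Sph\subset\R^3$, which precesses in the field of all the others:
\begin{equation}\label{eq:HS}
\frac{d}{dt}u_h(t,x)=u_h(t,x)\times\frac h\pi\sum_{y\neq x}\frac{u_h(t,x)-u_h(t,y)}{|x-y|^2}.
\end{equation}
The formal limit as $h\to0^+$, found in \cite{ZS,LSc}, is the \emph{half-wave maps equation}
\begin{equation}\label{eq:HWM}
\partial_tu=u\times|D|u,\qquad |u|=1,
\end{equation}
where $|D|=(-\Delta)^{1/2}$. This equation is quasilinear, its linearization at a constant has no dispersion, and its energy $\int u\cdot|D|u$ is scale invariant.

A general scheme for limits of this kind is due to Kirkpatrick, Lenzmann and Staffilani \cite{KLS}, who built on \cite{SSB} and treated discrete NLS equations. The asymptotics of the lattice symbol show that the conserved energy controls a fractional Sobolev norm of the interpolated solution, uniformly in $h$. Compactness produces a weak solution, and uniqueness of weak solutions identifies it. In \cite{KLS} the last step follows from the embedding $H^s\subset L^\infty$ for $s>\frac12$. For \eqref{eq:HWM} it is the main difficulty.

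The following was known. Lenzmann and Sok \cite{LSo} proved that the periodic chain \eqref{eq:HS} converges along subsequences to some global weak solution, and that it converges for short times if the data are regular. Weak solutions on the line were constructed in \cite{Liu}. G\'erard and Lenzmann found a Lax pair \cite{GL1} and solved \eqref{eq:HWM} globally for rational data \cite{GL2}. More recently they showed that, on the circle, the flow on rational data extends continuously to the energy space \cite{GL3}. Tang and Tian \cite{TT} treat the energy space on the line, again through limits of rational solutions. In higher dimensions, see \cite{KS,KK} for global regularity with small data and \cite{EFS} for a uniqueness result.

The approximation by rational solutions selects one weak solution for each datum. To our knowledge it was open whether there are others, and hence whether the spin chain converges to the selected one. As far as we know, it was also open whether smooth data of arbitrary size stay smooth. Theorems \ref{thm:unique}--\ref{thm:reg} below give the following answers.

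\begin{itemize}
\item On the line and on the circle, weak solutions of \eqref{eq:HWM} are unique and conserve energy.
\item On the line and on the circle, chains with asymptotically inverse-square couplings converge to this solution, strongly in the energy space. The chain does not have to be integrable.
\item On the circle, regularity in $H^s$ persists for all times if $s>\frac32$.
\end{itemize}

\section{Formulation of the Main Results}

Let $\X$ be either $\R$ or $\T=\R/2\pi\Z$. For $0<h\leq1$, we put $\X_h=h\Z$ in the first case, and $\X_h=h\Z/2\pi\Z$ in the second, where $2\pi/h$ is required to be an integer. Functions on $\T$ and $\T_h$ are regarded as periodic functions. We write $\delta_yf(x)=f(x+y)-f(x)$.

\begin{defin}[Inverse-square kernel]
A sequence $J=(J_n)_{n=1}^\infty$ of nonnegative numbers is an {\bf inverse-square kernel} if $J_1>0$ and $n^2J_n\to1/\pi$ as $n\to\infty$.
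\end{defin}

We fix such a kernel and consider the initial-value problem
\begin{equation}\label{eq:chain}
\frac{d}{dt}u_h=u_h\times\mathcal L_hu_h,\qquad u_h(0)=v_h:\X_h\to\Sph.
\end{equation}
The operator $\mathcal L_h$ and the associated energy are
$$
\mathcal L_hf=-\frac1h\sum_{n\neq0}J_{|n|}\,\delta_{nh}f,\qquad
E_h(f)=\sum_{n\geq1}J_n\sum_{x\in\X_h}|\delta_{nh}f(x)|^2 .
$$
If $E_h(v_h)<\infty$, then \eqref{eq:chain} has a unique global solution; see Proposition \ref{prop:chain}.

\begin{remark}
These are the kernels of class $\mathcal K_{1/2}$ in \cite{KLS} with $J_1>0$, up to a normalization that fixes the unit of time. The choice $J_n=1/(\pi n^2)$ gives \eqref{eq:HS}.
\end{remark}

For the continuum problem, we use the seminorm
$$
[f]^2=\frac1{2\pi}\int_\X\int_\R\frac{|\delta_yf(x)|^2}{y^2}\,dy\,dx=\big\||D|^{1/2}f\big\|_{L^2}^2
$$
and the energy space $\mathcal E=\{v:\X\to\Sph:[v]<\infty\}$. No limit at infinity is imposed when $\X=\R$. Convergence $v_j\to v$ in $\mathcal E$ means that $v_j\to v$ in $L^2_\loc$ and $[v_j-v]\to0$. For $u\in\mathcal E$, the distribution $u\times|D|u$ acts on a test function $\phi$ by
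\begin{equation}\label{eq:N}
\mathcal N(u;\phi)=\frac1{2\pi}\int_\X\int_\R\frac{\big(u(x)\times u(x+y)\big)\cdot\delta_y\phi(x)}{y^2}\,dy\,dx .
\end{equation}
Since $u(x)\times u(x+y)=u(x)\times\delta_yu(x)$, we have $|\mathcal N(u;\phi)|\leq[u][\phi]$.

\begin{defin}[Weak solution]\label{def:weak}
Let $I$ be an interval. A map $u\in C^0(I;L^2_\loc(\X))$ with values in $\Sph$ is a {\bf weak solution} of \eqref{eq:HWM} if $[u(t)]^2$ is integrable on compact subintervals of $I$ and
$$
\int_\X\phi\cdot\big(u(t_2)-u(t_1)\big)\,dx=\int_{t_1}^{t_2}\mathcal N(u(t);\phi)\,dt
$$
for all $t_1,t_2\in I$ and $\phi\in C_0^\infty(\X;\R^3)$.
\end{defin}

Continuity in time is no restriction. If $u$ is a distributional solution with $[u]\in L^2_t$ and $\chi$ is a spatial cutoff, then $\chi u\in L^2_tH^{1/2}_x\cap H^1_tH^{-1/2}_x\subset C^0_tL^2_x$.

\begin{thm}[Unconditional Uniqueness]\label{thm:unique}
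Let $\X=\R$ or $\X=\T$.
\begin{itemize}
\item[(i)] Two weak solutions on $I$ that agree at one time agree on all of $I$.
\item[(ii)] For every $v\in\mathcal E$, the weak solution with $u(0)=v$ exists on $I=\R$, belongs to $C^0(\R;\mathcal E)$, and satisfies $[u(t)]=[v]$ for all $t$.
\end{itemize}
In particular, every weak solution conserves energy.
\end{thm}

For a function $f$ on $\X_h$, let $p_hf$ be its piecewise linear interpolation, and let $q_hf$ be the step function equal to $f(x)$ on $[x,x+h)$. We discretize $v\in\mathcal E$ by normalized cell averages:
\begin{equation}\label{eq:avg}
v_h(x)=\frac{\bar v_h(x)}{|\bar v_h(x)|},\qquad\bar v_h(x)=\frac1h\int_x^{x+h}v(y)\,dy .
\end{equation}
This is well defined for small $h$ by Lemma \ref{lem:limits}.

\begin{thm}[Continuum Limit]\label{thm:limit}
Let $\X=\R$ or $\X=\T$, let $v\in\mathcal E$, and let $u$ be the weak solution with $u(0)=v$. Suppose that $v_h:\X_h\to\Sph$ satisfy $\sup_hE_h(v_h)<\infty$ and $p_hv_h\to v$ in $L^2_\loc$. Then, for every $t_0>0$, the solutions of \eqref{eq:chain} satisfy
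$$
p_hu_h\to u\quad\text{in }C^0([-t_0,t_0];L^2_\loc)\quad\text{as }h\to0^+ .
$$
If in addition $E_h(v_h)\to[v]^2$, then
$$
\sup_{|t|\leq t_0}\,[p_hu_h(t)-u(t)]\to0 .
$$
The data \eqref{eq:avg} satisfy all of these hypotheses.
\end{thm}

\begin{thm}[Global Regularity]\label{thm:reg}
Let $v\in H^s(\T;\Sph)$ with $s>\frac32$. Then the weak solution with $u(0)=v$ belongs to $C^0(\R;H^s(\T))$. If $v$ is smooth, then $u\in C^\infty(\R\times\T)$.
\end{thm}

\begin{remark}
1.) The existence of an energy-conserving flow is not new; see \cite{GL3,TT}. We obtain Theorem \ref{thm:unique}(ii) independently, from the spin chain and part (i).

2.) The Toeplitz operator $T_U$ used below is the Lax operator of \cite{GL2,GL3}. The explicit formula and the stability property in Section \ref{sec:reg} were found in \cite{GL3} for the solutions constructed there, following G\'erard's formula for the Benjamin--Ono equation \cite{G}. We include short proofs of both.

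3.) The obstacle to using the Lax pair for a weak solution is that the Szeg\H{o} projection does not preserve the algebra $H^{1/2}\cap L^\infty$, so that powers of $T_U$ cannot be differentiated directly. Our main observation is that the resolvent at \emph{real} spectral parameters, applied to a constant, does stay in this algebra. We differentiate there and then continue analytically in the parameter.

4.) We do not prove persistence of regularity on the line or for $\frac12<s\leq\frac32$, and we obtain no rate for the growth of $\|u(t)\|_{H^s}$.
\end{remark}

\subsection*{Plan of the Paper}
Section \ref{sec:prelim} compares discrete and continuous energies and introduces a holomorphic evolution equation. Section \ref{sec:discrete} treats the spin chain and its compactness as $h\to0^+$. Theorems \ref{thm:unique} and \ref{thm:limit} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:reg} in Section \ref{sec:reg}. Two estimates needed there are proved in the appendices.

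\section{Preliminaries}\label{sec:prelim}

\subsection{Discrete energy and interpolation}
The symbol of $\mathcal L_h$ is $\omega(h\xi)/h$, where $\omega(k)=2\sum_{n\geq1}J_n(1-\cos nk)$. The function $\omega$ is continuous, and it is positive outside $2\pi\Z$ because $J_1>0$. As in \cite[Lemma A.1]{KLS}, dominated convergence for Riemann sums gives
\begin{equation}\label{eq:omega}
\frac{\omega(k)}{|k|}=2|k|\sum_{n\geq1}n^2J_n\frac{1-\cos nk}{(nk)^2}\to\frac2\pi\int_0^\infty\frac{1-\cos y}{y^2}\,dy=1\quad\text{as }k\to0 .
\end{equation}
In particular $\omega(k)\leq C|k|$ on $\R$.

Let $\mathcal Fw(\xi)=(2\pi)^{-1/2}\int_\X we^{-ix\xi}dx$. In this subsection, integrals in $\xi$ run over $\R\setminus\{0\}$ if $\X=\R$, and denote sums over $\Z\setminus\{0\}$ if $\X=\T$. If $w$ is bounded and $\delta_yw\in L^2$ for a.\,e.~$y$, then $\mathcal Fw$ is a function away from the origin, and $[w]^2=\int|\xi||\mathcal Fw|^2d\xi$.

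The next lemma is an exact form of the uniform norm equivalence in \cite{KLS}.

\begin{lemma}[Energy identity]\label{lem:energy}
There is a continuous $2\pi$-periodic function $m>0$ with $m(0)=1$ such that
$$
E_h(f)=\int m(h\xi)\,|\xi|\,|\mathcal F(p_hf)(\xi)|^2\,d\xi
$$
for all $h$ and all bounded $f:\X_h\to\R^3$ with $E_h(f)<\infty$. In particular, $[p_hf]^2\leq CE_h(f)$ with $C$ independent of $h$.
\end{lemma}

\begin{proof}
Since $J_1>0$, we have $\delta_hf\in\ell^2$. The function $g(\xi)=(2\pi)^{-1/2}\sum_x\delta_hf(x)e^{-ix\xi}$ has period $2\pi/h$. Writing $\delta_{nh}f$ as a sum of $n$ translates of $\delta_hf$, Parseval's identity gives
$$
E_h(f)=h\int_{-\pi<h\xi\leq\pi}\frac{\omega(h\xi)}{4\sin^2(h\xi/2)}\,|g(\xi)|^2\,d\xi .
$$
On the other hand, $(p_hf)'=h^{-1}q_h\delta_hf$, so that
$$
|\xi||\mathcal F(p_hf)(\xi)|^2=h\,\frac{4\sin^2(h\xi/2)}{|h\xi|^3}\,|g(\xi)|^2 .
$$
Summing over periods, we obtain the identity with $m=\omega/\omega_0$, where
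$$
\omega_0(k)=16\sin^4(k/2)\sum_{l\in\Z}|k+2\pi l|^{-3}.
$$
This function is continuous and positive outside $2\pi\Z$, and $\omega_0(k)/|k|\to1$ as $k\to0$. By \eqref{eq:omega}, $m$ has the stated properties.
\end{proof}

\begin{lemma}\label{lem:limits}
\begin{itemize}
\item[(i)] Let $h\to0^+$ along a sequence. Suppose that $f_h:\X_h\to\Sph$ have bounded energies and that $p_hf_h\to w$ in $L^2_\loc$. Then $q_hf_h\to w$ in $L^2_\loc$, $w\in\mathcal E$, and $[w]^2\leq\liminf E_h(f_h)$. If $E_h(f_h)\to[w]^2$, then $[p_hf_h-w]\to0$.
\item[(ii)] For $v\in\mathcal E$, the data \eqref{eq:avg} are defined for small $h$. They satisfy $p_hv_h\to v$ in $L^2_\loc$ and $E_h(v_h)\to[v]^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have
\begin{equation}\label{eq:pq}
\|p_hf-q_hf\|_{L^2}^2\leq h\sum_x|\delta_hf(x)|^2\leq hJ_1^{-1}E_h(f).
\end{equation}
Hence $q_hf_h\to w$ and $|w|=1$. Lemma \ref{lem:energy} and Fatou's lemma give $[w]<\infty$. The functions $g_h=|\xi|^{1/2}\mathcal F(p_hf_h)$ are bounded in $L^2$. They converge weakly to $g=|\xi|^{1/2}\mathcal Fw$, because $p_hf_h\to w$ as tempered distributions. The multipliers $m(h\xi)^{\pm1/2}$ are bounded and tend to $1$ pointwise. Thus $m(h\xi)^{1/2}g_h$ also converges weakly to $g$, and its squared norm is $E_h(f_h)$. This gives the inequality. If the norms converge to that of $g$, then $m(h\xi)^{1/2}g_h\to g$ strongly, and so $g_h\to g$ strongly.

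(ii) Since $|v|=1$, we have for every $x\in\X_h$
$$
1-|\bar v_h(x)|^2=\frac1{2h^2}\iint_{[x,x+h]^2}|v(y)-v(y')|^2\,dy\,dy'\leq\eps_h:=\frac12\int_{|y|\leq h}\frac{\|\delta_yv\|_{L^2}^2}{y^2}\,dy,
$$
and $\eps_h\to0$. So $v_h$ is defined for small $h$, and $q_hv_h\to v$ in $L^2_\loc$. The map $a\mapsto a/|a|$ is $r^{-1}$-Lipschitz on $\{|a|\geq r\}$. Together with Jensen's inequality, this yields
$$
(1-\eps_h)E_h(v_h)\leq E_h(\bar v_h)\leq\frac1h\sum_{n\geq1}J_n\|\delta_{nh}v\|_{L^2}^2=\int\frac{\omega(h\xi)}h|\mathcal Fv|^2\,d\xi .
$$
The right side tends to $[v]^2$ by \eqref{eq:omega} and dominated convergence. Now apply \eqref{eq:pq} and part (i).
\end{proof}

\subsection{Toeplitz operators and a bounded factorization}
We now work with $\C^{2\times2}$-valued functions of $\theta\in\T$. A prime denotes $\partial_\theta$, the identity matrix is $\1$, and $|X|$ is the operator norm of a matrix $X$. We put
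$$
\hat f(n)=\frac1{2\pi}\int_\T fe^{-in\theta}\,d\theta,\qquad\|f\|^2=\frac1{2\pi}\int_\T\tr(f^*f)\,d\theta .
$$
Let $\Pi$ be the orthogonal projection onto $L^2_+=\{f\in L^2:\hat f(n)=0\text{ for }n<0\}$, and write $f_+=\Pi f$ and $f_-=f-f_+$. We identify elements of $L^2_+$ with holomorphic functions on the unit disc $\D$, so that
\begin{equation}\label{eq:cauchy}
(\Pi f)(z)=\frac1{2\pi}\int_\T f\,k_z\,d\theta,\qquad k_z(\theta)=(1-ze^{-i\theta})^{-1}.
\end{equation}

Let $\mathcal C$ be the set of measurable $V$ with $V=V^*$ and $|V|\leq1$ a.\,e. For $V\in\mathcal C$, the Toeplitz operator $T_Vf=\Pi(Vf)$ is a self-adjoint contraction on $L^2_+$. For $\mu\in\D$ we define
\begin{equation}\label{eq:F}
F_V(\cdot,\mu)=(1-\mu T_V)^{-1}\1=\sum_{k\geq0}\mu^k\,T_V^k\1 .
\end{equation}
The operator $T_V$ acts on each column separately, again as a contraction. Hence every Fourier coefficient of $T_V^k\1$ has operator norm at most $1$. Note that $\partial_\mu F_V(\cdot,0)=V_+$, which determines $V$ because $V$ is Hermitian.

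Part (i) of the next lemma is the classical factorization of a positive matrix function \cite{WM,HL}.

\begin{lemma}[Bounded factorization]\label{lem:factor}
Let $V\in\mathcal C$, and let $\mu$ be real with $|\mu|\leq\frac14$. Put $F=F_V(\cdot,\mu)$, $W=\1-\mu V$, $G=F^*W$ and $R=\hat F(0)$.
\begin{itemize}
\item[(i)] We have $G\in L^2_+$, $\hat G(0)=\1$ and $|R-\1|\leq\frac13$. Almost everywhere on $\T$,
$$
GF=F^*WF=R,\qquad FR^{-1}G=\1,\qquad|F|\leq\tfrac43 .
$$
\item[(ii)] For $\tilde V\in\mathcal C$, we have $\|F-F_{\tilde V}(\cdot,\mu)\|\leq\|V-\tilde V\|$. Moreover $[F]\leq[V]$, and $F\in H^1$ if $V\in H^1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By definition $\Pi(WF)=\1$. So $G=(WF)^*$ lies in $L^2_+$ and has mean $\1$. The integrable function $GF=F^*WF$ has no negative Fourier modes and is Hermitian. It is therefore constant, equal to $\hat G(0)\hat F(0)=R$. By \eqref{eq:F}, $|R-\1|\leq\sum_{k\geq1}4^{-k}=\frac13$. Thus $R$ is invertible and $R^{-1}G=F^{-1}$. Finally, $\frac34F^*F\leq F^*WF\leq\frac43\1$.

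(ii) With $\tilde F=F_{\tilde V}(\cdot,\mu)$, the resolvent identity reads
$$
F-\tilde F=\mu(1-\mu T_V)^{-1}\Pi\big((V-\tilde V)\tilde F\big).
$$
By (i), the norm of the right side is at most $\frac14\cdot\frac43\cdot\frac43\|V-\tilde V\|$. The map $V\mapsto F$ commutes with translations. Hence $\|\delta_yF\|\leq\|\delta_yV\|$ for all $y$, which gives the remaining claims.
\end{proof}

\subsection{A holomorphic evolution equation}
Fix $\gamma\in\{0,1\}$. The value $\gamma=0$ will correspond to the circle and $\gamma=1$ to the line. Put
$$
\rho(\theta)=1-\gamma\cos\theta,\qquad p(z)=z-\tfrac\gamma2(1+z^2),
$$
so that $p(e^{i\theta})=e^{i\theta}\rho(\theta)$. Let $\mathcal H$ be the set of functions on $\D\times\D$ of the form
$$
F(z,\mu)=\1+\sum_{k\geq1}\sum_{n\geq0}a_{n,k}z^n\mu^k,\qquad a_{n,k}\in\C^{2\times2},\quad|a_{n,k}|\leq1 .
$$
We give $\mathcal H$ the topology of convergence of the coefficients, which is that of locally uniform convergence. For $F\in\mathcal H$ we define
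\begin{align*}
P_F(z,\mu)&=\partial_z\partial_\mu F(z,0)\,F(z,\mu)-\mu^{-1}\partial_zF(z,\mu),\\
\mathcal G(F)(z,\mu)&=i\,p(z)P_F(z,\mu)+\tfrac{i\gamma}2\,F(z,\mu)F(0,\mu)^{-1}P_F(0,\bar\mu)^* .
\end{align*}
We have $\partial_zF(z,0)=0$ and $|F(0,\mu)-\1|\leq|\mu|/(1-|\mu|)$. Therefore $\mathcal G(F)$ is holomorphic on $\Omega=\D\times\{|\mu|<\frac12\}$. On compact subsets of $\Omega$, it is bounded uniformly in $F\in\mathcal H$ and depends continuously on $F$.

A continuous map $F:I\to\mathcal H$ is called a solution of
\begin{equation}\label{eq:holo}
\partial_tF=\mathcal G(F)
\end{equation}
if the time-integrated form of this equation holds at every point of $\Omega$. Uniqueness follows from Ovsyannikov's iteration for Cauchy--Kovalevskaya problems; cf.~\cite{Ni}.

\begin{lemma}\label{lem:CK}
Two solutions of \eqref{eq:holo} that agree at one time agree on $I$.
\end{lemma}

\begin{proof}
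Let $|f|_r$ be the supremum of $|f(z,\mu)|$ over $|z|\leq r$ and $|\mu|\leq\frac14$. Take $F,\tilde F\in\mathcal H$, put $d=F-\tilde F$, and let $\frac14\leq r'<r\leq\frac12$. Cauchy's estimate in $z$ and the maximum principle in $\mu$ give
$$
|\mu^{-1}\partial_zd|_{r'}\leq4(r-r')^{-1}|d|_r .
$$
At $\mu=0$ this also bounds $\partial_z\partial_\mu d(z,0)$. All factors in $\mathcal G$ are bounded by absolute constants for $|z|\leq\frac12$ and $|\mu|\leq\frac14$. Hence there is an absolute constant $L$ with
$$
|\mathcal G(F)-\mathcal G(\tilde F)|_{r'}\leq L(r-r')^{-1}|d|_r .
$$
Now let $F,\tilde F$ be solutions with $d(t_1)=0$. We apply this bound $n$ times, with equally spaced radii between $\frac14$ and $\frac12$, and obtain
$$
|d(t)|_{1/4}\leq C\,\frac{(4Ln|t-t_1|)^n}{n!}\leq C\,(4eL|t-t_1|)^n .
$$
If $|t-t_1|<(4eL)^{-1}$, then $|d(t)|_{1/4}=0$, and so $d(t)=0$ by analyticity. Repeating this step covers $I$.
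\end{proof}

For $V\in\mathcal C$ we have $F_V\in\mathcal H$. If $V_j\to V$ in $L^2$ within $\mathcal C$, then $T_{V_j}\to T_V$ strongly. Thus
\begin{equation}\label{eq:cont}
V\mapsto F_V\quad\text{is continuous from }(\mathcal C,\|\cdot\|)\text{ to }\mathcal H .
\end{equation}
The next lemma computes the error in \eqref{eq:holo} along a path that is smooth in $\theta$. Note that $V_-'=(V_+')^*$ for Hermitian $V$.

\begin{lemma}\label{lem:tangent}
Let $V(t)\in\mathcal C$ be trigonometric polynomials of bounded degree whose coefficients are absolutely continuous in $t$. Put
$$
r=\partial_tV+\rho\,(VV_+'+V_-'V).
$$
For real $\mu$ with $0<|\mu|\leq\frac14$, and in the notation of Lemma \ref{lem:factor}, the map $t\mapsto F\in L^2_+$ is absolutely continuous, and for a.\,e.~$t$
\begin{equation}\label{eq:tangent}
\partial_tF=\mathcal G(F_V)(\cdot,\mu)+\mu\,FR^{-1}\Pi(F^*rF).
\end{equation}
\end{lemma}

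\begin{proof}
Absolute continuity follows from that of $t\mapsto T_{V(t)}$ in operator norm. Differentiating $\Pi(WF)=\1$, we see that $W\partial_tF-\mu(\partial_tV)F$ has only negative modes. This remains true after multiplying on the left by the bounded function $F^*$. Since $G\,\partial_tF\in L^2_+$, we get $G\,\partial_tF=\mu\Pi(F^*(\partial_tV)F)$, that is,
\begin{equation}\label{eq:dF}
\partial_tF=\mu\,FR^{-1}\Pi\big(F^*(\partial_tV)F\big).
\end{equation}

Write $P=P_{F_V}(\cdot,\mu)$. As $\partial_\theta=iz\partial_z$ on $L^2_+$, we have $V_+'F-\mu^{-1}F'=izP$. Set $Y=izGP\in L^2_+$. Then $\hat Y(0)=0$ and $\hat Y(1)=iP(0)$. Differentiating $F^*WF=R$ in $\theta$ gives $F^*WF'+(F')^*WF=\mu F^*V'F$. Consequently,
$$
Y+Y^*=F^*\big(WV_+'+V_-'W-V'\big)F=-\mu\,F^*(VV_+'+V_-'V)F ,
$$
and so
$$
\mu F^*(\partial_tV)F=\rho Y+(\rho Y)^*+\mu F^*rF .
$$
The function $\rho Y=ipGP$ lies in $L^2_+$ and has mean $-\frac{i\gamma}2P(0)$. Hence
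$$
\Pi\big(\rho Y+(\rho Y)^*\big)=ipGP+\tfrac{i\gamma}2P(0)^* .
$$
We insert this into \eqref{eq:dF} and use $FR^{-1}G=\1$ and $R=F_V(0,\mu)$. This gives \eqref{eq:tangent}.
\end{proof}

\section{Discrete Evolution Problem and Compactness}\label{sec:discrete}

\begin{prop}\label{prop:chain}
Let $v_h:\X_h\to\Sph$ have finite energy. Then \eqref{eq:chain} has a unique solution $u_h\in C^1(\R;\ell^\infty)$. It takes values in $\Sph$ and satisfies $E_h(u_h(t))=E_h(v_h)$.
\end{prop}

\begin{proof}
As $\sum J_n<\infty$, the operator $\mathcal L_h$ is bounded on $\ell^\infty$ and on $\ell^2$. The first fact gives uniqueness. By the Cauchy--Schwarz inequality, $\mathcal L_hv_h\in\ell^2$. Thus $w=u_h-v_h$ has to solve an ordinary differential equation in $\ell^2$ with a locally Lipschitz right side. Its solution preserves $|u_h|=1$. Therefore $\|\partial_tw\|_{\ell^2}\leq C(1+\|w\|_{\ell^2})$, with $C$ depending on $h$ and $v_h$, and the solution is global. Finally, $\frac d{dt}E_h(u_h)=2h\sum_x\partial_tu_h\cdot\mathcal L_hu_h=0$.
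\end{proof}

\begin{prop}[Compactness]\label{prop:compact}
Let $h\to0^+$ along a sequence. Suppose that $v_h:\X_h\to\Sph$ have bounded energies and that $p_hv_h\to v$ in $L^2_\loc$. Then a subsequence of $p_hu_h$ converges in $C^0([-t_0,t_0];L^2_\loc)$, for every $t_0$, to a weak solution $u$ on $\R$ with
$$
u(0)=v,\qquad[u(t)]^2\leq\limsup E_h(v_h)\quad\text{for all }t\in\R .
$$
\end{prop}

\begin{proof}
Let $\phi\in C_0^\infty(\X;\R^3)$. Symmetrizing in $x$ and $x+nh$, we find
\begin{equation}\label{eq:discweak}
\frac d{dt}\,h\sum_{x}\phi\cdot u_h=\frac12\sum_{x}\sum_{n\neq0}J_{|n|}\big(u_h(x)\times u_h(x+nh)\big)\cdot\delta_{nh}\phi(x).
\end{equation}
We have $J_n\leq Cn^{-2}$ and $\sum_x|\delta_{nh}\phi|^2\leq Ch^{-1}\min\{(nh)^2,1\}$. By the Cauchy--Schwarz inequality and conservation of energy, the right side of \eqref{eq:discweak} is bounded uniformly in $h$ and $t$. For the same reason, given $0<\eta<1$, the terms with $|nh|\notin[\eta,\eta^{-1}]$ contribute at most $C\eta^{1/2}$.

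The functions $p_hu_h(t)$ are bounded by $1$, and their seminorms are bounded by Lemma \ref{lem:energy}. So they lie in a fixed compact subset of $L^2_\loc$. On this set, convergence in $L^2_\loc$ is the same as convergence against a countable dense family of test functions. Moreover, $\int\phi\cdot p_hu_h=h\sum_x\phi\cdot u_h+O(h)$, and the last sum is Lipschitz in $t$ uniformly in $h$. The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence that converges as claimed to some $u\in C^0(\R;L^2_\loc)$. Lemma \ref{lem:limits}(i) shows that $u(t)\in\mathcal E$, with the stated bound, and that $q_hu_h(t)\to u(t)$ in $L^2_\loc$.

It remains to pass to the limit in \eqref{eq:discweak}. Fix $t$ and put $y_h=h\lfloor y/h\rfloor$. The terms with $\eta\leq|nh|\leq\eta^{-1}$ add up to
$$
\frac12\int_{\eta\leq|y_h|\leq\eta^{-1}}\frac{J_{|y_h|/h}}{h^2}\int_\X\big(q_hu_h(x)\times q_hu_h(x+y_h)\big)\cdot\delta_{y_h}q_h\phi(x)\,dx\,dy .
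$$
Here $h^{-2}J_{|y_h|/h}\to1/(\pi y^2)$ boundedly, and the inner integral converges boundedly for each $y$. The limit is the part of \eqref{eq:N} with $\eta\leq|y|\leq\eta^{-1}$. Letting $\eta\to0$, we see that the right side of \eqref{eq:discweak} tends to $\mathcal N(u(t);\phi)$. Dominated convergence in $t$ completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:limit}}\label{sec:proof}

Let $u$ be any weak solution on an interval $I$. We will show that it gives rise to a solution of \eqref{eq:holo}.

\subsubsection*{\bf Reduction to the circle}
If $\X=\T$, take $\gamma=0$. If $\X=\R$, take $\gamma=1$ and regard $u$ as a function of $\theta\in\T$ through $x=-\cot(\theta/2)$. Then $dx=d\theta/\rho$ and
$$
\frac{dx_1\,dx_2}{(x_1-x_2)^2}=\frac{d\theta_1\,d\theta_2}{4\sin^2((\theta_1-\theta_2)/2)}=\sum_{l\in\Z}\frac{d\theta_1\,d\theta_2}{(\theta_1-\theta_2+2\pi l)^2}.
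$$
So this substitution turns $[\,\cdot\,]$ and $\mathcal N$ on $\R$ into the same expressions on $\T$. In both cases $u\in C^0(I;L^2(\T))$, and the test function $\phi=\rho\psi$ gives
\begin{equation}\label{eq:circle}
\int_\T\psi\cdot\big(u(t_2)-u(t_1)\big)\,d\theta=\int_{t_1}^{t_2}\mathcal N(u(t);\rho\psi)\,dt .
\end{equation}
When $\gamma=1$, this holds at first for smooth $\psi$ vanishing near $\theta=0$. It extends to all smooth $\psi$, since $\rho\psi\chi(\theta/\eps)\to0$ in $H^1$ as $\eps\to0$ for any cutoff function $\chi$.

Thus, for a.\,e.~$t$, we have $\partial_tu=\rho\,u\times|D|u$ and $\|\partial_tu\|_{H^{-1/2}}\leq C[u]$. Let $U=u_1\sigma_1+u_2\sigma_2+u_3\sigma_3$, where the $\sigma_j$ are the Pauli matrices. Then $U\in\mathcal C$, $U^2=\1$, and
$$
\partial_tU=-\tfrac i2\rho\,\big(U\,|D|U-(|D|U)\,U\big).
$$
Multiplication is continuous from $H^{1/2}\times H^{-1/2}$ to distributions, so the Leibniz rule gives $UU'+U'U=0$. Together with $|D|U=-i(U_+'-U_-')$, this yields
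\begin{equation}\label{eq:matrix}
\partial_tU+\rho\,(UU_+'+U_-'U)=0\quad\text{in }\mathcal D'(\T),\text{ for a.\,e. }t .
\end{equation}

\subsubsection*{\bf The holomorphic equation}
This is the main step.

\begin{prop}\label{prop:key}
The map $t\mapsto F_{U(t)}$ solves \eqref{eq:holo} on $I$.
\end{prop}

\begin{proof}
The map is continuous by \eqref{eq:cont}. Both sides of the integrated equation are holomorphic on $\Omega$. By the identity theorem, it is enough to prove it for fixed $z\in\D$ and fixed real $\mu$ with $0<|\mu|\leq\frac14$.

Let $U^N(t)$ be the $N$-th Fej\'er mean of $U(t)$. It belongs to $\mathcal C$, and its coefficients are locally absolutely continuous by \eqref{eq:circle}. We apply Lemma \ref{lem:tangent} to $V=U^N$, and denote the corresponding objects by $F^N$, $R^N$ and $r^N$. We evaluate \eqref{eq:tangent} at $z$ and integrate over $[t_1,t_2]\subset I$. By \eqref{eq:cont} and bounded convergence, the terms not containing $r^N$ converge to the corresponding terms for $F_U$. The factor $F^N(z)(R^N)^{-1}$ is bounded. In view of \eqref{eq:cauchy}, it remains to show that
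\begin{equation}\label{eq:goal}
\int_{t_1}^{t_2}\Big|\int_\T r^N_{bc}\,\varphi^N\,d\theta\Big|\,dt\to0,\qquad\text{where }\varphi^N=\overline{F^N_{ba}}\,F^N_{cd}\,k_z ,
\end{equation}
for all matrix indices $a,b,c,d$.

Call a sequence of scalar functions \emph{admissible} if it is bounded in $H^{1/2}\cap L^\infty$ and converges in $L^2$. Such a sequence converges weakly in $H^{1/2}$. Products of admissible sequences are admissible, because
\begin{equation}\label{eq:algebra}
[fg]\leq\|f\|_{L^\infty}[g]+[f]\,\|g\|_{L^\infty}.
\end{equation}
Fix a time at which $[U]<\infty$, equation \eqref{eq:matrix} holds, and $\partial_tU^N$ is the Fej\'er mean of $\partial_tU\in H^{-1/2}$ for every $N$. Almost every time has these properties. The entries of $U^N$ form admissible sequences. By Lemma \ref{lem:factor}, so do the entries of $F^N$; this is where we use that $\mu$ is real. Thus $\varphi^N$ is admissible. Let $\varphi\in H^{1/2}\cap L^\infty$ be its limit.

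With $\langle\cdot,\cdot\rangle$ denoting the bilinear pairing of $H^{-1/2}$ and $H^{1/2}$, we have
\begin{equation}\label{eq:pair}
\begin{split}
\int_\T r^N_{bc}\varphi^N\,d\theta=\big\langle\partial_tU^N_{bc},\varphi^N\big\rangle
&+\sum_e\big\langle(U^N_+)'_{ec},\rho\,U^N_{be}\varphi^N\big\rangle\\
&+\sum_e\big\langle(U^N_-)'_{be},\rho\,U^N_{ec}\varphi^N\big\rangle .
\end{split}
\end{equation}
In each pairing, the first entry is the Fej\'er mean of a fixed element of $H^{-1/2}$, and so converges strongly. The second entry is admissible, and so converges weakly in $H^{1/2}$. Hence \eqref{eq:pair} tends to
$$
\Lambda(\varphi):=\langle\partial_tU_{bc},\varphi\rangle+\sum_e\big\langle(U_+)'_{ec},\rho\,U_{be}\varphi\big\rangle+\sum_e\big\langle(U_-)'_{be},\rho\,U_{ec}\varphi\big\rangle .
$$
The functional $\Lambda$ vanishes on smooth functions by \eqref{eq:matrix}, and it is continuous along admissible sequences. The Fej\'er means of $\varphi$ are smooth and admissible. Therefore $\Lambda(\varphi)=0$.

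Finally, Lemma \ref{lem:factor} and \eqref{eq:algebra} bound \eqref{eq:pair} by $C(1+[u(t)]^2)$, uniformly in $N$. This is integrable in $t$ by Definition \ref{def:weak}. Dominated convergence gives \eqref{eq:goal}.
\end{proof}

\subsubsection*{\bf Uniqueness and conservation of energy}
Suppose that two weak solutions $u,\tilde u$ agree at one time. By Proposition \ref{prop:key} and Lemma \ref{lem:CK}, we have $F_{U(t)}=F_{\tilde U(t)}$ on $I$. Since $F_V$ determines $V$, this proves Theorem \ref{thm:unique}(i).

Now let $v\in\mathcal E$. We apply Proposition \ref{prop:compact} to the data \eqref{eq:avg}. By Lemma \ref{lem:limits}(ii), we obtain a weak solution on $\R$ with $u(0)=v$ and $[u(t)]\leq[v]$ for all $t\in\R$. Fix $t$ and repeat the construction with the datum $u(t)$. By uniqueness, the resulting solution is $u(t+\cdot)$. Its energy bound at time $-t$ reads $[v]\leq[u(t)]$. So the energy is conserved.

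The map $t\mapsto|D|^{1/2}u(t)\in L^2$ is weakly continuous and has constant norm. It is therefore continuous, which proves (ii). An arbitrary weak solution has finite energy at some time, so it coincides with a time translate of one of these solutions. This proves Theorem \ref{thm:unique}. \qed

\subsubsection*{\bf Convergence of the chain}
Let $v_h$ be as in Theorem \ref{thm:limit}. By Proposition \ref{prop:compact} and Theorem \ref{thm:unique}, every sequence $h\to0^+$ has a subsequence along which $p_hu_h\to u$ in $C^0([-t_0,t_0];L^2_\loc)$. Hence the whole family converges.

Assume in addition that $E_h(v_h)\to[v]^2$. Take any sequence $h\to0^+$ and times $t_h\to t$ in $[-t_0,t_0]$. Then $p_hu_h(t_h)\to u(t)$ in $L^2_\loc$, and
$$
E_h(u_h(t_h))=E_h(v_h)\to[v]^2=[u(t)]^2 .
$$
Lemma \ref{lem:limits}(i) gives $[p_hu_h(t_h)-u(t)]\to0$. Also $[u(t_h)-u(t)]\to0$. Since $[-t_0,t_0]$ is compact, the convergence is uniform in time. The last assertion of Theorem \ref{thm:limit} is Lemma \ref{lem:limits}(ii). \qed

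\section{Proof of Theorem \ref{thm:reg}}\label{sec:reg}

Here $\X=\T$ and $\gamma=0$. We write $U_0=U(0)$ and $T=T_{U_0}$. Let $S$ be multiplication by $z$ on $L^2_+$, and let $Mf=\hat f(0)$ be the projection onto constants. Then
$$
S^*S=1,\qquad SS^*=1-M,\qquad S^*TS=T .
$$
Following \cite{GL3}, we consider the contraction $\Sigma=\Sigma_t=e^{-itT}S^*$. It satisfies
\begin{equation}\label{eq:defect}
\Sigma\Sigma^*=1,\qquad\|f\|^2-\|\Sigma f\|^2=\|Mf\|^2 .
\end{equation}
From $TS^*=S^*T(1-M)$ we get $T\Sigma=\Sigma T-\Sigma TM$, and by induction
\begin{equation}\label{eq:comm}
T\Sigma^l=\Sigma^lT-\sum_{j=0}^{l-1}\Sigma^{l-j}TM\Sigma^j .
\end{equation}
All these operators act column by column. In particular, they commute with right multiplication by constant matrices.

\subsubsection*{\bf Explicit formula and stability}
We first recover two facts from \cite{GL3}.

\begin{lemma}\label{lem:stable}
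For all $t\in\R$ and $f\in L^2_+$, we have $\Sigma_t^nf\to0$ as $n\to\infty$. Moreover,
\begin{equation}\label{eq:tail}
\|\Sigma_t^n\Pi U_0\|^2=2\sum_{j\geq n}|\hat u(t,j)|^2\quad\text{for }n\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $b_{n,k}(t)=M\Sigma_t^nT^k\1$. Then $|b_{n,k}|\leq1$, $b_{0,0}=\1$, and $b_{n,0}=0$ for $n\geq1$. We have $\partial_t\Sigma^n=-i\sum_{l=1}^n\Sigma^{n-l}T\Sigma^l$. Using \eqref{eq:comm}, we find
$$
\partial_tb_{n,k}=-in\,b_{n,k+1}+i\sum_{j=0}^{n-1}(n-j)\,b_{n-j,1}\,b_{j,k}.
$$
This says that $\sum b_{n,k}z^n\mu^k\in\mathcal H$ solves \eqref{eq:holo} with $\gamma=0$. At $t=0$ it equals $F_{U_0}$. By Proposition \ref{prop:key} and Lemma \ref{lem:CK}, $b_{n,k}(t)$ is the $n$-th Fourier coefficient of $T_{U(t)}^k\1$. In particular,
$$
\hat U(t,n)=M\Sigma_t^n\Pi U_0\quad(n\geq0),\qquad\|\Pi U(t)\|^2=\tr b_{0,2}=\|\Pi U_0\|^2 .
$$
Summing the second identity in \eqref{eq:defect} along the orbit of $\Pi U_0$ now gives \eqref{eq:tail}.

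Let $\mathcal S$ be the closed subspace of all $f$ with $\Sigma^nf\to0$. It contains every constant matrix $c$. By \eqref{eq:tail}, it also contains $Tc=(\Pi U_0)c$. If $\Sigma^lg=0$, then \eqref{eq:comm} shows that $\Sigma^lTg\in\mathcal S$, and so $Tg\in\mathcal S$. Any $f\in\mathcal S$ is the limit of the vectors $f-(\Sigma^*)^l\Sigma^lf\in\ker\Sigma^l$. Hence $\mathcal S$ is invariant under $T$. As $\Sigma Sf=e^{-itT}f$, it is then invariant under $S$. Thus $\mathcal S$ contains all polynomials, and $\mathcal S=L^2_+$.
\end{proof}

\subsubsection*{\bf A Lipschitz bound}
By \eqref{eq:tail}, regularity of $u(t)$ amounts to a rate of decay for $\Sigma_t^n\Pi U_0$. We obtain one from a commutator argument in the spirit of Mourre \cite{Mo}. The operator $D=-i\partial_\theta\geq0$ on $L^2_+$ satisfies $(D+1)S^*=S^*D$, but its commutator with $T$ is not compact. The constraint $U_0^2=\1$ allows us to correct this by passing to
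$$
A=\tfrac12(D+TDT).
$$
Fix $t_0>0$ and put $\kappa=\min\{s,2\}\in(\frac32,2]$. The next lemma is proved in Appendix \ref{app:comm}.

\begin{lemma}\label{lem:mourre}
The operator $A$ is self-adjoint and nonnegative on $L^2_+$ with domain $H^1\cap L^2_+$, and $\Pi U_0\in\Dom A^\kappa$. There are compact operators $\Gamma_t$, norm continuous in $t$, and a constant $C_0$ with the following property. For $|t|\leq t_0$, $n\geq0$ and $f\in\Dom A^\kappa$, we have $\Sigma_tf\in\Dom A^\kappa$ and
\begin{equation}\label{eq:mourre}
\|(A+n+1)^\kappa\Sigma_tf\|\leq\|(A+n)^\kappa f\|+\kappa n^{\kappa-1}\|\Gamma_tf\|+C_0\|f\| .
\end{equation}
\end{lemma}

The compact term is small on average. We claim that there are numbers $\eps_N\to0$ such that
\begin{equation}\label{eq:average}
\sum_{n=0}^{N-1}\|\Gamma_t\Sigma_t^nf\|\leq\eps_NN\|f\|\quad\text{for all }|t|\leq t_0\text{ and }f\in L^2_+ .
\end{equation}
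Indeed, $Q_l=(\Sigma_t^*)^l\Sigma_t^l$ is an orthogonal projection, and $\|\Gamma_tQ_l\|=\|\Sigma_t^l\Gamma_t^*\|$. This quantity is continuous in $t$. It decreases to $0$ as $l\to\infty$, by Lemma \ref{lem:stable} and compactness of $\Gamma_t^*$. By Dini's theorem, the convergence is uniform for $|t|\leq t_0$. Moreover,
$$
\sum_{n\geq0}\|(1-Q_l)\Sigma_t^nf\|^2=\sum_{n\geq0}\big(\|\Sigma_t^nf\|^2-\|\Sigma_t^{n+l}f\|^2\big)\leq l\,\|f\|^2 .
$$
So the left side of \eqref{eq:average} is at most $\big(N\|\Gamma_tQ_l\|+\sqrt{Nl}\,\|\Gamma_t\|\big)\|f\|$. Taking $l=\lfloor\sqrt N\rfloor$ proves the claim.

Now put $f_n=\Sigma_t^n\Pi U_0$ and $y_n=\|(A+n)^\kappa f_n\|$. Since $A\geq0$, we have $n^\kappa\|f_n\|\leq y_n$. We sum \eqref{eq:mourre} over $N\leq n<2N$, apply \eqref{eq:average} to $f_N$, and use that $\|f_n\|$ is nonincreasing. This gives
$$
y_{2N}\leq y_N+\big(\kappa(2N)^{\kappa-1}\eps_NN+C_0N\big)\|f_N\|\leq\big(1+4\eps_N+C_0N^{1-\kappa}\big)\,y_N .
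$$
The last factor in parentheses tends to $1$. Also, $y_1$ is bounded for $|t|\leq t_0$, by \eqref{eq:mourre} with $n=0$. Hence $y_{2^j}\leq C_\delta2^{\delta j}$ for every $\delta>0$, uniformly for $|t|\leq t_0$. Choose $\delta<\kappa-\frac32$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality on dyadic blocks,
\begin{equation}\label{eq:lip}
\sup_{|t|\leq t_0}\sum_{n\in\Z}|n|\,|\hat u(t,n)|\leq C\sum_{j\geq0}2^{3j/2}\,2^{(\delta-\kappa)j}<\infty .
\end{equation}

\subsubsection*{\bf Conclusion}
By \eqref{eq:lip} and Lemma \ref{lem:sobolev} in Appendix \ref{app:sob}, we have $u(t)\in H^s$ for $|t|\leq t_0$, and $\|u(t)\|_{H^s}$ is continuous in $t$. As $u\in C^0(\R;L^2)$, it is also weakly continuous in $H^s$, and hence strongly continuous. Since $t_0$ was arbitrary, $u\in C^0(\R;H^s)$. If $v$ is smooth, this holds for every $s$, and the equation gives smoothness in $t$. This proves Theorem \ref{thm:reg}. \qed

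\appendix

\section{Commutator Bounds}\label{app:comm}

\begin{proof}[Proof of Lemma \ref{lem:mourre}]
Write $H^r_+=H^r\cap L^2_+$. Since $U_0\in H^\kappa$ and $\kappa-1>\frac12$, the operator $T$ is bounded on $H^r_+$ for $0\leq r\leq\kappa$. The commutator $T_1=DT-TD$ is the Toeplitz operator with symbol $DU_0$. It is bounded on $H^r_+$ for $0\leq r\leq\kappa-1$, and $T_1^*=-T_1$.

Let $\mathcal J$ be the Banach space of operators $X$ on $L^2_+$ such that $X$ and $X^*$ are Hilbert--Schmidt from $L^2_+$ to $H^{\kappa-1}_+$. It contains $M$. It is preserved by left and right multiplication with $T$, $T_1$, $S$, $S^*$ and $e^{-itT}$, because these operators and their adjoints are bounded on both spaces.

\medskip
{\bf Step 1: the operator $K=1-T^2$.} Since $U_0^2=\1$, we have $Kf=\Pi\big(U_0(1-\Pi)(U_0f)\big)$. So $K$ acts on Fourier coefficients by the blocks
$$
K_{jk}=\sum_{l\geq1}\hat U_0(j+l)\,\hat U_0(-l-k),\qquad j,k\geq0 .
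$$
By Minkowski's inequality,
$$
\Big(\sum_{j,k}(1+j)^{2\kappa}|K_{jk}|^2\Big)^{1/2}\leq C\|U_0\|_{H^\kappa}^2\sum_{l\geq1}l^{-\kappa}<\infty .
$$
As $K$ is self-adjoint, the same holds with the weight $(1+k)^{2\kappa}$. Using $(1+j)^{\kappa-1}k\leq(1+j)^\kappa+(1+k)^\kappa$, we conclude that $DK$ and the closure of $KD$ belong to $\mathcal J$.

\medskip
{\bf Step 2: the domain of $A$.} On $H^1_+$, the operator $A$ is symmetric and nonnegative, and
\begin{equation}\label{eq:AD}
A=D+\tfrac12(TT_1-KD).
\end{equation}
Thus $A-D$ is bounded. It follows that $A$ is self-adjoint on $H^1_+$ and has compact resolvent. By interpolation, $\Dom A^r=H^r_+$ with equivalent norms for $0\leq r\leq1$. Since $A$ maps $H^\kappa_+$ into $H^{\kappa-1}_+$, we get $\Pi U_0\in\Dom A^\kappa$.

\medskip
{\bf Step 3: the commutator with $\Sigma_t$.} On $H^1_+$ we compute
$$
AT-TA=\tfrac12(KDT-TDK)\in\mathcal J .
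$$
Next, $DS^*-S^*D=-S^*$. For $X=T$ and $X=T_1$ we have $XS^*-S^*X=-S^*XM\in\mathcal J$. Hence \eqref{eq:AD} and Step 1 give $(A+1)S^*-S^*A\in\mathcal J$. Finally, as $T$ is bounded on $H^1_+$,
$$
Ae^{-itT}-e^{-itT}A=-i\int_0^te^{-i(t-\tau)T}(AT-TA)\,e^{-i\tau T}\,d\tau .
$$
Altogether, $\Gamma_t:=(A+1)\Sigma_t-\Sigma_tA$ extends to an element of $\mathcal J$ that depends continuously on $t$. In particular, it is compact.

\medskip
{\bf Step 4: fractional powers.} Take an orthonormal basis of eigenvectors of $A$, with eigenvalues $\lambda_j\geq0$. In this basis, the matrix entries of $\Gamma_t$ and $\Sigma_t$ satisfy $\Gamma_{jk}=(\lambda_j+1-\lambda_k)\Sigma_{jk}$. By the mean value theorem,
$$
\big((\lambda_j+n+1)^\kappa-(\lambda_k+n)^\kappa\big)\Sigma_{jk}=\kappa(n+\xi_{jk})^{\kappa-1}\Gamma_{jk}
$$
with $0\leq\xi_{jk}\leq1+\lambda_j+\lambda_k$. Since $0<\kappa-1\leq1$, the right side equals $\kappa n^{\kappa-1}\Gamma_{jk}+B_{jk}$, where
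$$
|B_{jk}|\leq\kappa(1+\lambda_j+\lambda_k)^{\kappa-1}|\Gamma_{jk}| .
$$
By Steps 2 and 3, these are the entries of an operator $B$ whose Hilbert--Schmidt norm is at most some $C_0$, uniformly in $n\geq0$ and $|t|\leq t_0$. Comparing coefficients in the eigenbasis, we find for $f\in\Dom A^\kappa$ that $\Sigma_tf\in\Dom A^\kappa$ and
$$
(A+n+1)^\kappa\Sigma_tf=\Sigma_t(A+n)^\kappa f+\kappa n^{\kappa-1}\Gamma_tf+Bf .
$$
As $\Sigma_t$ is a contraction, \eqref{eq:mourre} follows.
\end{proof}

\section{Propagation of Sobolev Norms}\label{app:sob}

The following is the usual energy estimate, in a form that needs no a-priori knowledge of $H^s$ regularity. We use the norm $\|u\|_{H^s}^2=\sum(1+|n|)^{2s}|\hat u(n)|^2$.

\begin{lemma}\label{lem:sobolev}
Let $s>0$, and let $u$ be a weak solution on $I\times\T$ with $\sum_n|n||\hat u(t,n)|\leq L$ for all $t\in I$. Then
$$
\|u(t_2)\|_{H^s}\leq e^{C_sL|t_2-t_1|}\,\|u(t_1)\|_{H^s}\quad\text{for all }t_1,t_2\in I .
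$$
\end{lemma}

\begin{proof}
Let $w(n)=\min\{1+|n|,N\}^{2s}$ and $X(t)=\sum w(n)|\hat u(t,n)|^2$. The function $\partial_tu=u\times|D|u$ is bounded, so $X$ is Lipschitz. For a.\,e.~$t$,
$$
\frac{dX}{dt}=2\sum_{a+b+c=0}|b|\,w(c)\det\big(\hat u(a),\hat u(b),\hat u(c)\big),
$$
and the sum converges absolutely. The determinant is antisymmetric in $(a,b,c)$. We may therefore replace $2|b|w(c)$ by $\frac13\Delta$, where
$$
\Delta=(|b|-|a|)\big(w(c)-w(b)\big)-(|c|-|b|)\big(w(b)-w(a)\big)
$$
is also antisymmetric. It suffices to estimate the terms with $|a|\leq|b|\leq|c|$. For these, $|c|-|b|\leq|a|$ and
$$
1\leq\frac{w(c)}{w(b)}\leq\Big(1+\frac{|a|}{1+|b|}\Big)^{2s}\leq1+C_s\frac{|a|}{1+|b|}.
$$
Hence $|\Delta|\leq C_s|a|\,w(b)^{1/2}w(c)^{1/2}$. The Cauchy--Schwarz inequality gives $|dX/dt|\leq C_sLX$. We apply Gronwall's inequality and let $N\to\infty$.
\end{proof}

\end{document}
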